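\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{condition}[theorem]{Condition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Prob}{\mathbf{Pr}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newcommand{\Tmix}{T_{\mathrm{mix}}}

\title{Sampling and Counting $C_4$-Free Graphs\\ Beyond the Critical Window}
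\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the random graph $G(n,p)$ conditioned to contain no $4$-cycle, using a Bochner identity and a matrix that depends on the current graph.
Belief propagation was known to describe this model only in an initial part of the critical window $p=\Theta(n^{-2/3})$.
We obtain two results beyond that range.
\begin{itemize}
\item The mixing threshold of the Glauber dynamics is $p=n^{-1/3}$, up to logarithmic factors.
For $p\le n^{-1/3}(\log n)^{-15}$ the spectral gap is $(1-o(1))/\binom n2$, which is optimal.
For $n^{-1/3}\log n\le p\le 1/100$ the mixing time is superpolynomial.
\item We find the logarithmic asymptotics of the probability that $G(n,cn^{-2/3})$ is $C_4$-free, for every $c>0$.
In contrast to triangles, there is no phase transition in the window.
\end{itemize}
As consequences, we get an FPRAS for the probability of $C_4$-freeness throughout the fast regime, and an asymptotic formula for the logarithm of the fraction of $C_4$-free graphs among those with $m$ edges, up to $m=\Theta(n^{4/3}(\log n)^{1/3})$.
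\end{abstract}

\section{Introduction}

A random graph conditioned to avoid a fixed subgraph is one of the basic Gibbs distributions in combinatorics.
One would like to know how unlikely the conditioning is, and whether the conditioned graph can be generated efficiently.
The natural algorithm is the Glauber dynamics, which resamples one potential edge at a time.

A standard way to analyze this chain is \emph{spectral independence}~\cite{ALO20,CLV21}.
For a random set $G$, the influence matrix is
\[
\Psi(e,f)=\Prob[f\in G\mid e\in G]-\Prob[f\in G\mid e\notin G],
\]
and the goal is to bound $\lambda_{\max}(\Psi)$.
This is usually done through the \emph{total influence}, the largest absolute row sum of $\Psi$.

For a forbidden subgraph, such bounds stop working inside the \emph{critical window}, where a typical edge of $G(n,p)$ lies in a constant number of forbidden copies.
For triangles there is a good reason: Jenssen, Perkins, Potukuchi and Simkin~\cite{JPPS24b} proved that a phase transition occurs in the window.
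For $4$-cycles the window is $p=cn^{-2/3}$.
The model on the corresponding regular linear hypertree has the fixed-point equation $t=c^3\e^{-3t}$ and total influence $3t$ per generation, so it loses uniqueness at $c=(\e/3)^{1/3}\approx0.968$.
The same authors~\cite{JPPS26} recently computed non-existence probabilities for general subgraphs below this hypertree threshold.
That leaves the following question.

\begin{center}
\emph{Do $C_4$-free graphs undergo a phase transition in the critical window,\\ and if not, up to what density can they be sampled by local moves?}
\end{center}

Chen, Yang, Yin and Zhang~\cite{CYYZ24} introduced a way around total influence.
They invert the influence matrix on small blocks, glue the inverses into a sparse matrix $Q$, and bound $Q$ from below, for instance by a sum of squares.
They applied this to matchings on graphs of large girth and to independent sets on trees.

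We use a similar matrix $Q_G$ at every $C_4$-free graph $G$, with one block for each two non-edges that cannot be added together.
Its absolute row sums can be large, but its quadratic form is a sum of two squares plus a diagonal term that involves only the degrees of $G$.
A Bochner identity relates $Q_G$ to the spectral gap.
The second-order term of that identity, which can simply be discarded in the basic form of the method, pays for the graphs with atypically large degrees.

Let $N=\binom n2$ and $\lambda=p/(1-p)$, and let $\Omega$ be the set of $C_4$-free graphs on $[n]$.
The law of $G(n,p)$ conditioned on $\Omega$ is
\[
\mu(G)=\frac{\lambda^{|G|}}{Z},\qquad Z=\sum_{G\in\Omega}\lambda^{|G|},
\]
where $|G|$ is the number of edges.
The probability of the conditioning is $(1-p)^NZ$.

\paragraph{The Glauber dynamics.}
To our knowledge, no polynomial-time sampler for $\mu$ was known even at $p=cn^{-2/3}$ with $c$ a large constant.
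Our main theorem goes a factor $n^{1/3-o(1)}$ further.

\begin{theorem}\label{thm:fast}
Let $0<p\le n^{-1/3}(\log n)^{-15}$. Then
\[
\lambda_{\max}(\Psi)\le 1+O(1/\log n),
\]
and the Glauber dynamics on $\mu$ has spectral gap $(1-O(1/\log n))/N$.
Its mixing time is $O(n^{7/2}\log(n/p))$, and there is an FPRAS for the probability that $G(n,p)$ is $C_4$-free.
\end{theorem}

The spectral bounds are proved in Section~\ref{sec:SI}, and the algorithmic statements in Section~\ref{sec:alg}.
The exponent $1/3$ is best possible.

\begin{theorem}\label{thm:slow}
There is a constant $c_0>0$ such that, for all large $n$ and $n^{-1/3}\le p\le1/100$, the Glauber dynamics on $\mu$ has
\[
\Tmix\ge\tfrac14\exp\bigl(c_0\sqrt{np^3}\bigr).
\]
\end{theorem}

Theorem~\ref{thm:slow} is proved in Section~\ref{sec:slow}.
It concerns this chain only and is not a hardness result.
We have not tried to optimize the logarithmic gap between the two theorems.

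\paragraph{The non-existence probability.}
The spectral gap makes local statistics concentrate, which is enough to solve the model in the whole window.

\begin{theorem}\label{thm:window}
\begin{enumerate}
\item Fix $c>0$, and let $y>0$ solve $y\e^{y^3}=c$. Then
\[
\lim_{n\to\infty}n^{-4/3}\log\Prob\bigl[G(n,cn^{-2/3})\text{ is $C_4$-free}\bigr]=\frac y2+\frac{3y^4}{8}-\frac c2 .
\]
\item Fix $b>0$. Uniformly for $bn^{4/3}\le m\le\frac1{12}n^{4/3}(\log n)^{1/3}$, the number of $C_4$-free graphs on $[n]$ with $m$ edges is
\[
\binom Nm\exp\Bigl(-(2+o(1))\frac{m^4}{n^4}\Bigr).
\]
\end{enumerate}
\end{theorem}

Theorem~\ref{thm:window} is proved in Section~\ref{sec:window}.
The limit in the first part is the belief propagation prediction, obtained in~\cite{JPPS26} below the hypertree threshold.
It is analytic on $c>0$, so the window contains no phase transition.
In the second part, $2m^4/n^4$ is asymptotically the expected number of $4$-cycles in $G(n,m)$.
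The Poisson formula thus stays correct in the exponent even when the number of $4$-cycles per edge is of order $\log n$.

\subsection{Related work}

\paragraph{Forbidden subgraphs.}
Below the window, the non-existence probability follows from the inequality of Janson, \L uczak and Ruci\'nski~\cite{JLR90}.
Above it, $C_4$-free graphs are counted by the method of Kleitman and Winston~\cite{KW82} and its successors~\cite{KKS98,MS16}, which lose constant or logarithmic factors in $\log Z$.
Morris and Saxton~\cite{MS16} showed that the size of the largest $C_4$-free subgraph of $G(n,p)$ changes its behavior near $p=n^{-1/3}$.
The bottleneck in Theorem~\ref{thm:slow} is based on their blow-up construction.
Samplers for triangle-free graphs at the two ends of the window were given in~\cite{JPPS24a}.

\paragraph{Matrix criteria and Bochner identities.}
Chen, Chen, Chen, Yin and Zhang~\cite{CCCYZ25} proved rapid mixing on downward-closed families when a pairwise matrix is positive semidefinite at every configuration.
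G\"obel et al.~\cite{GJMPPS26} derived this criterion from a Bochner identity, following~\cite{BCDP06,KKO13}.
Lemma~\ref{lem:bochner} below is that identity.
Related inequalities have recently been applied to colorings~\cite{CL26,LO26}.
Our bound on $Q_G$ does not verify the criterion at graphs of large degree, and most of our work is in dealing with those graphs.

\paragraph{Convexity of subgraph counts.}
The weighted number of closed $4$-walks is the fourth power of a matrix norm, and so is convex; see~\cite{Hat10} for graph norms in general.
Our sum of squares is the Hessian form of this fact.
The triangle count is not convex, which is where the two models differ.

\section{Preliminaries}

\subsection{Notation and conventions}

A \emph{pair} is a $2$-element subset of $[n]$, and a graph is a set of pairs.
We write $d(x)=d_G(x)$ for degrees, and $G-x$ for the graph obtained by deleting all edges at $x$.
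A $j$-path has $j$ edges.
A pair $e\notin G$ is \emph{free} if $G+e\in\Omega$, and $F(G)$ is the set of free pairs.
Two distinct free pairs $e,f$ \emph{conflict} if $G+e+f\notin\Omega$.

We put $\ell=\log n$, assume that $n$ is large, and use $O(\cdot)$ for absolute constants.
Since $\Omega$ is closed under deleting edges, each pair is present with probability at most $p$ given all the others.
Hence $\mu$ is stochastically dominated by $G(n,p)$.

\subsection{Markov chains and spectral independence}

A step of the Glauber dynamics picks a uniformly random pair and resamples it from $\mu$ given the other pairs.
Its transition matrix is $P=I+L/((1+\lambda)N)$, where
\[
L\varphi(G)=\sum_{e\in G}\bigl(\varphi(G-e)-\varphi(G)\bigr)+\lambda\sum_{e\in F(G)}\nabla_e\varphi(G),
\qquad \nabla_e\varphi(G)=\varphi(G+e)-\varphi(G).
\]
The matrix $P$ is irreducible, reversible and positive semidefinite.
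The Dirichlet form of $L$ is
\[
\cE(\varphi)=-\E[\varphi L\varphi]=\sum_{G\in\Omega}\mu(G)\sum_{e\in G}\bigl(\varphi(G)-\varphi(G-e)\bigr)^2 .
\]
The mixing time $\Tmix$ is the number of steps needed, from the worst start, to reach total variation distance $1/4$.
We use two standard bounds~\cite{LP17}.
From a start $G$, distance $\varepsilon$ is reached within $\mathrm{gap}(P)^{-1}\log(1/(\varepsilon\mu(G)))$ steps.
Also, if $\mu(\Omega')\le1/2$ and a step from $\mu(\cdot\mid\Omega')$ leaves $\Omega'$ with probability at most $\delta$, then $\Tmix\ge1/(4\delta)$.

Write $\one_e$ for the indicator of $e\in G$.
Since $\Psi(e,f)=\mathrm{Cov}(\one_e,\one_f)/\Var(\one_e)$,
\begin{equation}\label{eq:SI}
\lambda_{\max}(\Psi)=\max_{v\ne0}\frac{\Var(\sum_ev_e\one_e)}{\sum_ev_e^2\Var(\one_e)} .
\end{equation}
We consider the influence matrix of $\mu$ itself, without pinnings.

\subsection{Counting toolkit}

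\begin{proposition}[Kleitman--Winston; see {\cite[Lemma 1]{Sam15}}]\label{prop:KW}
Let $H$ be a graph on at most $n$ vertices, let $\beta\in(0,1]$, and let $r,R$ be positive integers with $R\ge\e^{-\beta r}n$.
Suppose that every vertex set $U$ with $|U|\ge R$ spans at least $\beta\binom{|U|}2$ edges.
Then, for every $j\ge0$, $H$ has at most $\binom nr\binom Rj$ independent sets of size $r+j$.
\end{proposition}

\section{A Bochner criterion on conflict graphs}\label{sec:method}

Two conflicting pairs, taken in isolation, form the hardcore model on a single edge.
The influence matrix of that model is $\left(\begin{smallmatrix}1&-p\\-p&1\end{smallmatrix}\right)$, with inverse $\left(\begin{smallmatrix}1&p\\p&1\end{smallmatrix}\right)+O(p^2)$.
The rule of~\cite{CYYZ24} is to add up the local inverses and subtract the surplus copies of the identity.
To first order, the result agrees with the following matrix, which appears in the Bochner identity of Lemma~\ref{lem:bochner}.

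\begin{definition}[pairwise matrix at $G$]
For $G\in\Omega$, let $M_G\in\R^{F(G)\times F(G)}$ be the adjacency matrix of the conflict relation, and let $Q_G=I+pM_G$.
\end{definition}

For a pair $e$, let $\Omega_e=\{G\in\Omega:e\in G\}$.
Given a function $g:\Omega_e\to\R$, define
\begin{equation}\label{eq:av}
\av{\psi}=\sum_{G\in\Omega_e}\mu(G)g(G)^2\psi(G),\qquad
\cD=\sum_{G\in\Omega_e}\mu(G)\sum_{f\in G-e}\bigl(g(G)-g(G-f)\bigr)^2 .
\end{equation}
We need two conditions on a family of functions $w_e:\Omega_e\to[0,\infty)$.
The first bounds $Q_G$ up to a diagonal loss.
The second says that $g^2$ cannot concentrate where the loss is large unless $\cD$ is large too.

\begin{condition}[$w$-boundedness]\label{cond:bounded}
For every $G\in\Omega$, $Q_G\succeq\mathrm{diag}\bigl(1-w_e(G+e)\bigr)_{e\in F(G)}$.
\end{condition}

\begin{condition}[$\theta$-absorption]\label{cond:absorb}
For every pair $e$ and every $g:\Omega_e\to\R$, $\av{w_e}\le\theta(\av1+\cD)$.
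\end{condition}

\begin{theorem}\label{thm:method}
Suppose that $\lambda\le1$ and both conditions hold with $\theta\le1/2$. Then, for every $\varphi:\Omega\to\R$,
\begin{equation}\label{eq:poincare}
(1+\lambda)(1-\theta)\Var(\varphi)\le\cE(\varphi).
\end{equation}
Moreover, $(1-\theta)/N\le\mathrm{gap}(P)\le1/N$ and $\lambda_{\max}(\Psi)\le1/(1-\theta)$.
\end{theorem}

The proof rests on the following identity~\cite{BCDP06,KKO13,GJMPPS26}, which we verify for completeness.

\begin{lemma}\label{lem:bochner}
Let $\nabla\varphi(G)=(\nabla_e\varphi(G))_{e\in F(G)}$. Then
\[
\E[(L\varphi)^2]=\cH(\varphi)+\lambda(1+\lambda)\sum_{G\in\Omega}\mu(G)\,\nabla\varphi(G)^\top Q_G\nabla\varphi(G),
\]
where, with $(e,f)$ ranging over ordered pairs of distinct edges of $G$,
\[
\cH(\varphi)=\sum_{G\in\Omega}\mu(G)\sum_{(e,f)}\bigl(\varphi(G)-\varphi(G-e)-\varphi(G-f)+\varphi(G-e-f)\bigr)^2 .
\]
\end{lemma}

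\begin{proof}
Write $-L\varphi=\sum_e\psi_e$.
Here $\psi_e(G)$ equals $\varphi(G)-\varphi(G-e)$ if $e\in G$, equals $-\lambda\nabla_e\varphi(G)$ if $e\in F(G)$, and is zero otherwise.
Grouping $G$ with $G+e$ gives
\[
\E[\psi_e^2]=\lambda(1+\lambda)\sum_{G:\,e\in F(G)}\mu(G)\nabla_e\varphi(G)^2 .
\]
For $e\ne f$, group the graphs in $\E[\psi_e\psi_f]$ according to $G'=G\setminus\{e,f\}$.
A group contributes zero unless $e,f\in F(G')$.
If $e$ and $f$ conflict in $G'$, only $G'$ itself contributes, and it gives $\lambda^2\mu(G')\nabla_e\varphi(G')\nabla_f\varphi(G')$.
Otherwise the four graphs of the group together give
\[
\lambda^2\mu(G')\bigl(\nabla_e\varphi(G'+f)-\nabla_e\varphi(G')\bigr)\bigl(\nabla_f\varphi(G'+e)-\nabla_f\varphi(G')\bigr).
\]
The two brackets are equal, so this is the term of $\cH(\varphi)$ indexed by $G'+e+f$ and $(e,f)$.
Sum over $e,f$ and use $\lambda=(1+\lambda)p$.
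\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:method}]
For each $e$, take $g(G)=\varphi(G)-\varphi(G-e)$ in~\eqref{eq:av}.
Summed over $e$, the quantities $\av1$ and $\cD$ give $\cE(\varphi)$ and $\cH(\varphi)$.
As $\lambda\mu(G)=\mu(G+e)$, Lemma~\ref{lem:bochner} and the two conditions imply
\[
\E[(L\varphi)^2]\ge\cH(\varphi)+(1+\lambda)\bigl(\cE(\varphi)-\theta\cE(\varphi)-\theta\cH(\varphi)\bigr)\ge(1+\lambda)(1-\theta)\cE(\varphi).
\]
Applied to eigenfunctions, this shows that every nonzero eigenvalue of $-L$ is at least $(1+\lambda)(1-\theta)$.
This proves~\eqref{eq:poincare} and the lower bound on $\mathrm{gap}(P)$.

Next, $\cE(\sum_ev_e\one_e)=\sum_ev_e^2\E[\one_e]$, and $\E[\one_e]\le(1+\lambda)\Var(\one_e)$ because $\E[\one_e]\le p$.
So~\eqref{eq:SI} and~\eqref{eq:poincare} bound $\lambda_{\max}(\Psi)$, and the test function $\one_e$ gives $\mathrm{gap}(P)\le1/N$.
\end{proof}

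\section{Spectral independence in the $C_4$-free model}\label{sec:SI}

We verify the two conditions with $w_{ab}(G)=p(d_G(a)+d_G(b))$, by means of the following lemmas.

\begin{lemma}\label{lem:sos}
For every $G\in\Omega$, $M_G\succeq-\mathrm{diag}\bigl(d_G(a)+d_G(b)\bigr)_{ab\in F(G)}$.
\end{lemma}

\begin{lemma}\label{lem:degree}
Let $\lambda\le n^{-1/3}$. For every pair $e$, every $g:\Omega_e\to\R$ and every vertex $a$,
\[
\av{d(a)}=O(n^{1/3}\ell^{14})\,(\av1+\cD).
\]
\end{lemma}

\begin{proof}[Proof of the spectral bounds in Theorem~\ref{thm:fast}]
Lemma~\ref{lem:sos} gives Condition~\ref{cond:bounded}.
Lemma~\ref{lem:degree} gives Condition~\ref{cond:absorb} with $\theta=O(pn^{1/3}\ell^{14})=O(1/\ell)$.
Now apply Theorem~\ref{thm:method}.
\end{proof}

\subsection{A sum of squares (proof of Lemma~\ref{lem:sos})}

Let $v\in\R^{F(G)}$.
Let $X$ be the symmetric $n\times n$ matrix with $X_{ab}=v_{ab}$ for $ab\in F(G)$ and zeros elsewhere, and let $A$ be the adjacency matrix of $G$.
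The matrices $A$ and $X$ have zero diagonals and disjoint supports.
Two free pairs conflict exactly when they form a $4$-cycle together with two edges of $G$.

Distinct free pairs $ab$ and $bc$ conflict if and only if $a$ and $c$ have a common neighbor.
Since $G$ is $C_4$-free, $(A^2)_{ac}\in\{0,1\}$.
So the intersecting pairs contribute
\[
\sum_b\sum_{a\ne c}(A^2)_{ac}X_{ab}X_{bc}=\tr(A^2X^2)-\sum_{ab\in F(G)}(d(a)+d(b))v_{ab}^2
\]
to $v^\top M_Gv$.

Disjoint free pairs conflict if and only if $G$ contains one of the two perfect matchings between them.
It cannot contain both, since together they form a $4$-cycle.
Every nonzero term of
\[
\tr(XAXA)=\sum_{a,b,a',b'}X_{ab}A_{ba'}X_{a'b'}A_{b'a}
\]
has four distinct indices, and each ordered disjoint conflict occurs in exactly two terms.
So the disjoint pairs contribute $\frac12\tr(AXAX)$.

In the Frobenius norm, $\|AX\|^2=\tr(A^2X^2)$ and $\|AX+XA\|^2=2\tr(A^2X^2)+2\tr(AXAX)$. Therefore
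\[
v^\top M_Gv=\tfrac12\|AX\|^2+\tfrac14\|AX+XA\|^2-\sum_{ab\in F(G)}(d(a)+d(b))v_{ab}^2 ,
\]
which proves the lemma.\qed

\subsection{Resampling one neighborhood}

Here and in Section~\ref{sec:degree}, we fix $e$ and $g$ and assume $\lambda\le n^{-1/3}$.

Given a vertex $x$, split $\Omega_e$ into classes according to $G-x$.
Inside a class, $G$ is determined by
\[
I=I_x(G)=\{y:xy\in G-e\},\qquad\text{and}\qquad d(x)-1\le|I|\le d(x).
\]
The sets $I$ of one class form a family $\cI$ that is closed under taking subsets, and their weights are proportional to $\lambda^{|I|}$.
No two vertices of a member of $\cI$ have a common neighbor in $G-x$.

Let $\cD_x$ be the part of $\cD$ that comes from pairs $f\ni x$, so that $\sum_x\cD_x=2\cD$.
The next two lemmas are proved inside one class and then summed over the classes.
Inside a class we regard $g$ as a function of $I$.

\begin{lemma}\label{lem:onestep}
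Let $\Delta=\lceil4n^{2/3}\rceil$, and let $r_x(G)$ be the number of free pairs containing $x$.
\begin{enumerate}
\item[(a)] If the vertex set $U$ depends only on $G-x$, then $\av{|I_x\cap U|}\le2\lambda\av{|U|}+2\cD_x$.
\item[(b)] For every $j\ge0$, $\lambda\av{r_x\one[d(x)\le j]}\le2(j+1)\av1+2\cD_x$.
\item[(c)] $\av{\one[d(x)>2\Delta]}\le2^{-\Delta}\av1+4\cD_x/\Delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), multiply
\begin{equation}\label{eq:down}
g(I)^2\le2g(I-y)^2+2(g(I)-g(I-y))^2
\end{equation}
by $\lambda^{|I|}$, and sum over $I\in\cI$ and $y\in I\cap U$.
Each set occurs as $I-y$ at most $|U|$ times.

For (b), multiply $g(I)^2\le2g(I+y)^2+2(g(I+y)-g(I))^2$ by $\lambda^{|I|+1}$, and sum over $|I|\le j$ and free pairs $xy$.
Each set occurs as $I+y$ at most $j+1$ times.

For (c), let $\tau_j=\av{\one[|I_x|\ge j]}$ with $j>\Delta$.
Multiply~\eqref{eq:down} by $\lambda^{|I|}/|I|$, and sum over $|I|\ge j$ and $y\in I$. This gives
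\[
\tau_j\le\frac{2\lambda n}{\Delta}\tau_{j-1}+\frac{2\cD_x}{\Delta}\le\frac{\tau_{j-1}}2+\frac{2\cD_x}\Delta .
\]
Iterating from $\tau_\Delta\le\av1$ bounds $\tau_{2\Delta}$ as required.
\end{proof}

The next lemma says that $x$ has few neighbors of high degree.
For an integer $D\ge1$, let $U_{x,D}$ be the set of vertices of degree at least $D$ in $G-x$, and put
\[
B_D=\Bigl\lceil C_0\Bigl(\frac{n\ell^2}{D^2}+\frac{n^{2/3}}D+\ell^2\Bigr)\Bigr\rceil,
\]
where $C_0$ is a large absolute constant.

\begin{lemma}\label{lem:escape}
For every integer $K\ge B_D$,
\[
\av{\one[|I_x\cap U_{x,D}|\ge K]}\le\frac{80\,\ell B_D}{K}\,\cD_x+8n^{-19}\av1 .
\]
\end{lemma}

\begin{proof}
Fix a class, and write $U=U_{x,D}$ and $B=B_D$. We first show that
\begin{equation}\label{eq:count}
\lambda^B\cdot\#\{J\in\cI:J\subseteq U,\ |J|=B\}\le n^{-20}.
\end{equation}
Let $H$ be the graph on $U$ that joins two vertices when they have a common neighbor in $G-x$.
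The sets counted in~\eqref{eq:count} are independent in $H$.

Let $U'\subseteq U$ have at least $R=\lceil2n/D\rceil$ vertices, and let $k_z$ be the number of neighbors of $z$ in $U'$, taken in $G-x$.
Then $\sigma=\sum_zk_z\ge D|U'|\ge2n$.
Two vertices have at most one common neighbor, so the number of edges of $H$ inside $U'$ is
\[
\sum_z\binom{k_z}2\ge\frac12\Bigl(\frac{\sigma^2}n-\sigma\Bigr)\ge\frac{\sigma^2}{4n}\ge\frac{D^2}{2n}\binom{|U'|}2 .
\]
Proposition~\ref{prop:KW} therefore applies with $\beta=\min\{1,D^2/(2n)\}$ and $r=\lceil\ell/\beta\rceil$.
For large $C_0$, the integer $j=B-r$ is at least $2\e\lambda R$ and at least $(r+20)\log_2n$.
So the left side of~\eqref{eq:count} is at most $n^r(\e\lambda R/j)^j\le n^r2^{-j}\le n^{-20}$.

Now fix $W\subseteq U$ and consider the following process on $\cI$.
Each $y\in W$ has a Poisson clock of rate $1+\lambda$.
When the clock rings, $y$ is removed with probability $1-p$, and otherwise it is added if the result lies in $\cI$.
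This process is reversible for the weights $\lambda^{|I|}$.
Its Dirichlet form, evaluated at $g$, is the part $\cD_{x,W}$ of $\cD_x$ coming from pairs $xy$ with $y\in W$.
Let $T_s$ be its semigroup, with $s=20\ell$, and let $\chi_W(I)=\one[|I\cap W|\ge B]$.

All clocks ring by time $s$, except with probability at most $n\e^{-s}=n^{-19}$.
If they all do, a vertex of $W$ can be present at time $s$ only if its last ring was an attempted addition.
These last events are independent, each of probability at most $\lambda$.
By~\eqref{eq:count}, $T_s\chi_W\le2n^{-19}$ at every starting state.

In the weighted $L^2$ norm, the spectral theorem and the inequality $(1-\e^{-u})^2\le u$ give $\|g-T_sg\|^2\le s\cD_{x,W}$.
Also $(T_sg)^2\le T_s(g^2)$ pointwise.
Using reversibility,
\[
\av{\chi_W}\le2\|g-T_sg\|^2+2\av{T_s\chi_W}\le2s\cD_{x,W}+4n^{-19}\av1 .
\]

Finally, choose $W$ at random, including each vertex of $U$ independently with probability $B/K$.
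The mean of $\cD_{x,W}$ is at most $(B/K)\cD_x$.
If $|I\cap U|\ge K$, then $\chi_W(I)=1$ with probability at least $1/2$, because the median of $\mathrm{Bin}(K,B/K)$ is $B$.
Averaging the last display over $W$ proves the lemma.
\end{proof}

\subsection{Degrees under the weighted measure (proof of Lemma~\ref{lem:degree})}\label{sec:degree}

Let $d_0=\lfloor n^{1/3}/\ell^5\rfloor$, and call a vertex \emph{low} if its degree is at most $d_0$.
Lemma~\ref{lem:escape} controls the neighbors of $a$ that are not low, so the task is to show that there are few low vertices.

Call $x$ \emph{regular} in $G$ if it has at most $B_D$ neighbors in $U_{x,D}$ for every power of two $D\le n$.
If $x$ is irregular, then $|I_x\cap U_{x,D}|\ge B_D$ for one of these $D$.
Summing Lemma~\ref{lem:escape}, with $K=B_D$, over $D$ and $x$ gives
\begin{equation}\label{eq:irregular}
\av{\#\text{irregular vertices}}\le O(\ell^2)\cD+n^{-17}\av1 .
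\end{equation}

\begin{claim}\label{claim:free}
Suppose that $G$ has maximum degree at most $2\Delta$, that $x$ is low, and that $x$ and all its neighbors are regular. Then $r_x(G)\ge n/2$.
\end{claim}

\begin{proof}
Let $S(z)=\sum_{y:\,yz\in G}d(y)$.
A nonnegative integer is at most the sum of the powers of two that do not exceed it.
So for regular $z$, with $D$ running over powers of two,
\begin{equation}\label{eq:S}
S(z)\le d(z)+\sum_{D\le2\Delta}D\min\{d(z),B_D\}=O\bigl(\ell\sqrt{n\,d(z)}+\ell^2n^{2/3}\bigr).
\end{equation}
Here we used that the terms $\min\{Dd(z),C_0n\ell^2/D\}$ decay geometrically on both sides of their maximum.

In particular, $S(x)=O(\ell^2n^{2/3})$.
By~\eqref{eq:S} and the Cauchy--Schwarz inequality, the number of walks of length three from $x$ is
\[
\sum_{z:\,xz\in G}S(z)=O\bigl(\ell\sqrt{n\,d_0S(x)}+d_0\ell^2n^{2/3}\bigr)=O(n/\sqrt\ell).
\]
A pair $xy$ is free unless it is an edge or $y$ is the end of such a walk.
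\end{proof}

If the maximum degree is at most $2\Delta$, then at most $2\Delta+1$ vertices are equal or adjacent to a given irregular vertex.
By Claim~\ref{claim:free}, every $G\in\Omega_e$ thus satisfies
\[
\#\text{low}\le n\sum_x\one[d(x)>2\Delta]+(2\Delta+1)\,\#\text{irregular}+\frac2n\sum_xr_x\one[d(x)\le d_0].
\]
Multiply by $\lambda$, and bound the three terms by Lemma~\ref{lem:onestep}(c), by~\eqref{eq:irregular}, and by Lemma~\ref{lem:onestep}(b).
Since $\lambda n\le\Delta$ and $\lambda\Delta=O(n^{1/3})$, we obtain
\begin{equation}\label{eq:low}
\lambda\av{\#\text{low}}=O(n^{1/3}\ell^2)(\av1+\cD).
\end{equation}

Now let $U=U_{a,d_0}$ and $U'=[n]\setminus(U\cup\{a\})$.
Both sets depend only on $G-a$, and every vertex of $U'$ is low in $G$.
By Lemma~\ref{lem:onestep}(a) and~\eqref{eq:low},
\[
\av{|I_a\cap U'|}=O(n^{1/3}\ell^2)(\av1+\cD).
\]
We have $B_{d_0}=O(n^{1/3}\ell^{12})$.
Summing Lemma~\ref{lem:escape} over $B_{d_0}<K\le n$ gives
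\[
\av{|I_a\cap U|}\le(B_{d_0}+1)\av1+O(\ell^2B_{d_0})\cD=O(n^{1/3}\ell^{14})(\av1+\cD).
\]
The lemma follows, since $d(a)\le1+|I_a\cap U|+|I_a\cap U'|$.\qed

\subsection{Slow mixing when $p$ is large}\label{sec:slow}

The bottleneck consists of the subgraphs of a blown-up polarity graph~\cite{ERS66,MS16}.
We show that a typical such subgraph blocks every pair outside the blow-up.

\begin{proof}[Proof of Theorem~\ref{thm:slow}]
Choose a prime $q\in[4\sqrt{\lambda n},8\sqrt{\lambda n}]$, and split $[n]$ as evenly as possible into parts indexed by $\mathbb F_q^2$.
Since $n/q^2\ge1/(64\lambda)\ge1$, each part has between $1/(128\lambda)$ and $1/(8\lambda)$ vertices.

For parts $X=(X_1,X_2)$ and $Y=(Y_1,Y_2)$, possibly equal, write $X\sim Y$ if $X_2+Y_2=X_1Y_1$.
Two distinct parts have at most one common neighbor under $\sim$.
Let $\Gamma$ be the set of pairs $xy$ whose parts satisfy $X\sim Y$.
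Put $\Omega'=\{G\in\Omega:G\subseteq\Gamma\}$ and $\nu=\mu(\cdot\mid\Omega')$.
A random relabeling of a nonempty graph lies in $\Gamma$ with probability at most $|\Gamma|/N=O(1/q)$.
As $\mu$ is invariant under relabeling, $\mu(\Omega')\le\mu(\varnothing)+O(1/q)\le1/2$.

A \emph{block} is the set of pairs between two distinct parts $X\sim Y$.
Condition $\nu$ on all pairs outside one block, and let $x\in X$ and $y\in Y$.
We claim that
\begin{equation}\label{eq:block}
\Prob[xy\in G]\ge3\lambda/4,\qquad\Prob[x\text{ has a neighbor in }Y]\ge1/200 .
\end{equation}
Each pair of the block is present with probability at most $\lambda$.
So with probability at least $3/4$, $x$ has no neighbor in $Y$ and $y$ has no neighbor in $X$.
In that case $xy$ is free.
Indeed, suppose a $3$-path from $x$ to $y$ visits the parts $X,V,W,Y$.
Then $V$ and $Y$ are both common neighbors of $X$ and $W$, so $V=Y$ or $W=X$, and both are excluded.
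Adding $xy$ multiplies the weight by $\lambda$.
Hence $y$ is the unique neighbor of $x$ in $Y$ with probability at least $3\lambda/4$.
This gives the first bound in~\eqref{eq:block}, and summing over $y$ gives the second.

Now take $xy\notin\Gamma$, with parts $X$ and $Y$, so that $\delta=X_1Y_1-X_2-Y_2\ne0$.
A walk $X\sim V\sim W\sim Y$ is determined by $V_1$ and $W_1$, which are subject to the single equation
\[
(V_1-Y_1)(W_1-X_1)=\delta .
\]
There are $q-1$ solutions, with distinct values of $V_1$ and distinct values of $W_1$.
Discard the at most four with $V_1=X_1$, $W_1=Y_1$ or $V_1=W_1$.
Each remaining walk shares an inner part with at most two others.
So we can choose at least $(q-5)/3$ walks whose inner parts are all distinct and different from $X$ and $Y$.
The blocks used by these walks are then all distinct.

Expose the chosen walks one at a time, each in the order $XV$, $WY$, $VW$.
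By~\eqref{eq:block}, whatever has been exposed before, each walk yields a $3$-path from $x$ to $y$ with probability at least $200^{-2}\cdot3\lambda/4$. Thus
\[
\nu(xy\text{ is free})\le\exp(-\Omega(\lambda q))\le\exp\bigl(-c_0\sqrt{np^3}\bigr).
\]
A step can leave $\Omega'$ only by selecting a free pair outside $\Gamma$.
The bottleneck bound completes the proof.
\end{proof}

\section{Non-existence probability in the critical window}\label{sec:window}

Throughout this section, $\lambda=cn^{-2/3}$ with $0<c\le n^{1/100}$, and $y=y(c)$ solves $y\e^{y^3}=c$.
This range is covered by Theorem~\ref{thm:fast}, so~\eqref{eq:poincare} gives $\Var(\varphi)\le2\cE(\varphi)$.

\begin{lemma}\label{lem:density}
Uniformly in $c$, $\E|G|=(1+o(1))\,yn^{4/3}/2$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:window}]
We have $d\log Z/d\log c=\E|G|$ and $\log c=\log y+y^3$.
Integrating Lemma~\ref{lem:density} from $c=0$, where $Z=1$, gives
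\begin{equation}\label{eq:logZ}
\log Z=(1+o(1))\frac{n^{4/3}}2\Bigl(y+\frac{3y^4}4\Bigr).
\end{equation}
The first part follows, because the probability in question is $(1-p)^NZ$ and $\lambda/p\to1$.

For the second part, let $a_m$ be the fraction of $m$-edge graphs that are $C_4$-free.
It is nonincreasing in $m$.
Take any $y$ that is bounded away from zero and satisfies $y^3\le\ell/150$; then $c\le n^{1/100}$.
Since $\Var(|G|)\le2\E|G|$, some integer $m'=(1+o(1))yn^{4/3}/2$ satisfies
\[
Z/n^2\le a_{m'}\binom N{m'}\lambda^{m'}\le Z .
\]
By Stirling's formula and $\log(c/y)=y^3$,
\[
\log\Bigl(\binom N{m'}\lambda^{m'}\Bigr)=(1+o(1))\frac{n^{4/3}}2(y+y^4).
\]
Together with~\eqref{eq:logZ}, this gives $\log a_{m'}=-(1+o(1))y^4n^{4/3}/8$.

Given $m$ in the stated range, apply this with $y=2(1\pm\delta)m/n^{4/3}$ for a fixed $\delta\le1/10$.
The two resulting values of $m'$ lie on opposite sides of $m$.
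Use monotonicity and let $\delta\to0$.
\end{proof}

\subsection{The edge density (proof of Lemma~\ref{lem:density})}

Let $\hat c=\max\{c,1\}$ and $\eta=\hat c^{\,6}n^{-1/6}$.
For a pair $u$, a \emph{$u$-path} is a $3$-path in the complete graph that joins the two vertices of $u$. Define
\[
t_u(G)=\lambda^3\cdot\#\{\text{$u$-paths contained in }F(G)\},\qquad t=\E[t_u].
\]
By symmetry, $t$ does not depend on $u$.

\begin{claim}\label{claim:conc}
$\Var(t_u)=O(\eta^2)$.
\end{claim}

\begin{proof}
Let $D$ be the maximum degree of $G$, and let $f\in G$.
Deleting $f$ keeps all free pairs free.
The newly free pairs are among $f$ itself and the end pairs of the $3$-paths of $G$ through $f$, so there are $O(D^2)$ of them.
Let $k_f$ be the number of these that meet $u$.
Counting the paths of $G$ that start in $u$ gives $\sum_fk_f=O(D^3)$.

A pair lies in at most $n$ of the $u$-paths if it meets $u$, and in at most two otherwise. Therefore
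\[
\sum_{f\in G}\bigl(t_u(G-f)-t_u(G)\bigr)^2=O(\lambda^6)\sum_{f\in G}(D^4+n^2k_f^2)=O(\lambda^6n^2D^5).
\]
By domination, $\E[D^5]=O(\hat c^{\,5}n^{5/3})$.
So $\Var(t_u)\le2\cE(t_u)=O(\hat c^{\,11}n^{-1/3})$.
\end{proof}

The next claim is a Poisson approximation in the style of Stein and Chen~\cite{Che75}.

\begin{claim}\label{claim:poisson}
For every set $\mathcal U$ of at most three pairs, $\Prob[\mathcal U\subseteq F(G)]=\e^{-|\mathcal U|t}+O(\eta)$.
\end{claim}

\begin{proof}
Let $\xi(G)$ be the total number of $u$-paths in $G$ with $u\in\mathcal U$, and let $\Phi(z)=\E[z^{\xi}]$ for $z\in[0,1]$.
With $\pi$ running over the $u$-paths for all $u\in\mathcal U$,
\[
\Phi'(z)=\sum_\pi\E\bigl[\one[\pi\subseteq G]\,z^{\xi(G)-1}\bigr]
=\lambda^3\sum_\pi\E\bigl[\one[\pi\cap G=\varnothing,\ G\cup\pi\in\Omega]\,z^{\xi(G\cup\pi)-1}\bigr].
\]
Only $O(n)$ paths $\pi$ have an inner vertex in a pair of $\mathcal U$.
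Fix any other $\pi$, and let $V_0$ be the set of vertices of $\pi$ and of $\mathcal U$.
The last integrand equals $\one[\pi\subseteq F(G)]z^{\xi(G)}$ unless $G\cup\pi$ contains one of the following:
\begin{itemize}
\item a $4$-cycle that uses at least two pairs of $\pi$;
\item a $u$-path other than $\pi$, with $u\in\mathcal U$, that uses a pair of $\pi$.
\end{itemize}
Either subgraph has at most one vertex outside $V_0$.
So $G$ has an edge inside $V_0$, or two vertices of $V_0$ have a common neighbor in $G$.
By domination, this has probability $O(p+np^2)$.

The total error is $O(\lambda^3n+\lambda^3n^2(p+np^2))=O(\eta)$.
Using Claim~\ref{claim:conc},
\[
\Phi'(z)=\sum_{u\in\mathcal U}\E[t_uz^{\xi}]+O(\eta)=|\mathcal U|\,t\,\Phi(z)+O(\eta).
\]
Since $\Phi(1)=1$ and $t\ge0$, it follows that $\Phi(0)=\e^{-|\mathcal U|t}+O(\eta)$.
Finally, $\mathcal U\subseteq F(G)$ holds exactly when $\xi(G)=0$ and $\mathcal U\cap G=\varnothing$, and the second condition fails with probability $O(p)$.
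\end{proof}

Apply Claim~\ref{claim:poisson} to the three pairs of each $u$-path.
This gives $t=c^3\e^{-3t}+O(\hat c^{\,3}\eta)$.
The function $t\mapsto t-c^3\e^{-3t}$ has derivative at least $1$ and vanishes at $y^3$.
Hence $t=y^3+O(\hat c^{\,3}\eta)=y^3+o(1)$.

We also have $\e^{-y^3}=y/c\ge1/(\e\hat c)$, which is much larger than $\eta$.
Claim~\ref{claim:poisson} for a single pair now gives $\Prob[u\in F(G)]=(1+o(1))y/c$.
The lemma follows from $\E|G|=N\lambda\Prob[u\in F(G)]$.\qed

\section{Fast mixing and approximate counting}\label{sec:alg}

\begin{proof}[Proof of the algorithmic statements in Theorem~\ref{thm:fast}]
A $C_4$-free graph has at most $n^{3/2}$ edges~\cite{ERS66}.
Since $\lambda\le1$, this gives $\log Z=O(n^{3/2}\log n)$ and $\log(1/\mu(G))=O(n^{3/2}\log(n/p))$ for every $G\in\Omega$.
The mixing time bound now follows from the spectral gap.
From the empty graph, distance $\varepsilon$ is reached in $O(n^{7/2}\log n+n^2\log(1/\varepsilon))$ steps, uniformly in $p$.

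To approximate $Z$ within a factor $1\pm\varepsilon$, put $\lambda_i=\lambda(1+1/N)^{-i}$.
Stop at the first $k$ with $\lambda_k\le\varepsilon/(10N)$, so that $k=O(N\log(N/\varepsilon))$ and $1\le Z(\lambda_k)\le\e^{\varepsilon/10}$.
For $i<k$,
\[
\frac{Z(\lambda_{i+1})}{Z(\lambda_i)}=\E_{\lambda_i}\bigl[(1+1/N)^{-|G|}\bigr].
\]
The random variable on the right lies in $[1/\e,1]$, and the sampler applies at every $\lambda_i\le\lambda$.
So polynomially many samples estimate each ratio within a factor $1\pm\varepsilon/(10k)$, with failure probability at most $1/(4k)$.
Multiplying the estimates gives an FPRAS for $Z$, and hence for $(1-p)^NZ$.
\end{proof}

\end{document}
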